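\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\zs}{{\mathbb Z}}
\newcommand{\rs}{{\mathbb R}}
\newcommand{\cs}{{\mathbb C}}
\newcommand{\hs}{{\mathbb H}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}

\begin{document}
\title[Counting colored planar triangulations]
{Counting colored planar triangulations: a~solution of Tutte's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Enumeration -- Colored planar maps -- Chromatic sums -- Beraha numbers -- Theta functions}
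\subjclass[2020]{05A15, 05A16, 05C30, 05C31}

\begin{abstract}
We solve in closed form, for every $q$, the non-linear differential equation that Tutte found in 1982 for properly $q$-colored planar triangulations. We then determine the asymptotic behavior of their number for every real $q>0$. For four colors the growth constant is $6(\pi/K)^4$, where $K$ is the complete elliptic integral at the modulus for which $K=2E$. The average number of four-colorings of a 3-connected triangulation with $n$ vertices is asymptotic to $c\,\mu^{n-2}$, with explicit constants $c\simeq 12.40$ and $\mu\simeq 1.2616$. This answers a question of Tutte. We also prove that there is a phase transition at a value $q_c\in\left(\frac{3+\sqrt5}2,3\right)$, below which the exponent varies continuously with $q$. Finally, the Beraha numbers turn out to be exactly the values $q\in(0,4)$ for which Tutte's series has no singularity on the negative axis.
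\end{abstract}

\maketitle

\section{Introduction}

Tutte was led to count planar maps by the following question: how many proper four-colorings does a planar triangulation of given size have, on average? To approach it, he introduced the \emph{chromatic sums}
$$
h_n(q)=\sum_T \chi_T(q),
$$
where $T$ ranges over rooted triangulations of the sphere with $n$ vertices and $\chi_T$ is the chromatic polynomial. By convention, $h_2=q(q-1)$. After a decade of work, he proved~\cite{T82,T84} that $H(t)=\sum_{n\ge2}h_nt^n$ satisfies
\beq\label{ED}
2q^2(1-q)t+(qt+10H-6tH')H''+q(4-q)(20H-18tH'+9t^2H'')=0.
\eeq
This equation did not settle his question. In 1998 he wrote that ``we still lack an explicit formula or even an asymptotic approximation for our four-colour average''~\cite[Ch.~10]{T98}. Noy, Requil\'e and Ru\'e recall the problem as open in 2022~\cite{NRR}. Tutte had a second motive, which was to understand why chromatic polynomials of triangulations single out the \emph{Beraha numbers} $B_m=4\cos^2(\pi/m)$.

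Here is what was known about~\eqref{ED}. Tutte found explicit solutions for a few values of~$q$, starting in~\cite{T73}. Odlyzko and Richmond~\cite{OR} studied the singularities of $H$ in certain ranges of $q$. To our knowledge, the exponent $-5/2$ for large $q$ and the positivity argument of Section~\ref{sec:pos} go back to them, but this argument does not give the growth constant. Bernardi and Bousquet-M\'elou proved that $H$ is algebraic when $q\ne0,4$ has the form $2+2\cos(j\pi/m)$~\cite{BBM1}. They extended this result, and then~\eqref{ED} itself~\cite{BBM2}, to the Potts model. The three-state model was recently solved explicitly, with its asymptotics~\cite{BMN}. For $q=4$, Boukraa and Maillard computed $24000$ coefficients and estimated the growth constant to be $20.1378$~\cite{BM}.

\medskip
In this paper we answer Tutte's question, and its analogue for any number of colors. First, \emph{we solve~\eqref{ED} in closed form for all $q$}, in terms of three Lambert series (Theorem~\ref{thm:sol}). For four colors this gives
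\beq\label{explicit4}
h_{n+2}(4)=\frac{24}{(n+1)(n+2)}\,[x^n]\bigg(\sum_{m\ge1}m\,\sigma_1(m)(-x)^{m-1}\bigg)^{-n},
\eeq
where $\sigma_1(m)$ is the sum of the divisors of $m$.

Second, \emph{we determine the asymptotic behavior of $h_n(q)$ for all $q>0$} (Theorem~\ref{thm:asympt}). There is a critical value $q_c\in(B_5,3)$ such that
$$
h_n(q)\sim\begin{cases}
\kappa_+\,\rho_+^{-n}\,n^{-5/2}&\text{if } q\ge q_c \text{ or } q=B_5,\\[1mm]
\dfrac{\kappa_-}{\Gamma(-\ga)}\,(-\rho_-)^{-n}\,n^{-\ga-1}&\text{if } q=4\cos^2(\pi/\ga)<q_c,\ \ga>2,\ \ga\notin\zs.
\end{cases}
$$
All four constants $\rho_\pm,\kappa_\pm$ are explicit. In the two remaining cases, $q=1$ and $q=2$, one has $h_n=0$ for $n\ge3$. Third, \emph{for $0<q<4$, the series $H$ continues analytically along the whole negative axis if and only if $q$ is a Beraha number} (Theorem~\ref{thm:cont}). This property separates the Beraha numbers from the other algebraic cases of~\cite{BBM1}. Finally, we pass to 3-connected triangulations, for which Tutte asked his question, and \emph{we obtain the four-color average} (Theorem~\ref{thm:simple} and Corollary~\ref{cor:four}).

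\medskip
Let us say where our tools come from. Theta functions are classical in the study of loop and Potts models on random maps~\cite{BBG,GJSZ}, and the six-vertex model has a modular parametrization~\cite{EPZJ}. We found our formulas by uniformizing in this spirit the invariant equation of~\cite{BBM1}, but we prove them by direct verification. The function that expresses $t$ is a quotient of two pre-modular forms studied by Lin and Wang~\cite{LW}, and we rely on a theorem of Chen, Kuo, Lin and Wang~\cite{CKLW} on the zeros of one of them. Lemma~\ref{lem:crit} uses period conditions familiar from Chebotarev's minimal capacity problem. The regime $q<q_c$ is a random lattice counterpart of the Berker--Kadanoff phase, in which Saleur predicted cancellations at the Beraha numbers~\cite{Saleur}. Individual triangulations with chromatic roots near these numbers are constructed in~\cite{Mactabi}.

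\section{A glimpse at our approach: four colors}\label{sec:glimpse}

\subsection{A parametrization}
Let $E_2=1-24\sum_{m\ge1}\sigma_1(m)p^m$, and let $D=p\,d/dp$. For $q=4$, Equation~\eqref{ED} says that $G=H/4$ satisfies $(t+10G-6tG')G''=6t$. Its solution is given by
\beq\label{param4}
t=\frac{DE_2}{24}=-\sum_{m\ge1}m\,\sigma_1(m)p^m,\qquad H'(t)=E_2-1.
\eeq
Indeed, Chazy's equation $D^3E_2=E_2D^2E_2-\frac32(DE_2)^2$ reads $D^2t=E_2\,Dt-36t^2$. Define $G$ by $10G=Dt-t+\frac32t(E_2-1)$. Applying $D$ gives $G'=(E_2-1)/4$. Hence $t+10G-6tG'=Dt$ and $G''=6t/Dt$, as required. Lagrange inversion in the variable $x=-p$ then gives~\eqref{explicit4}, and the values $12,24,168,1656,\ldots$

\subsection{Singularities}
As $p$ decreases from $0$, the function $t$ increases until it reaches a critical point. This creates a singularity of $H$, which is dominant because the $h_n(4)$ are positive.

For $q<4$ there is a similar parametrization, with a new feature: $t$ has a finite negative limit as $p\to1$. This gives a second singularity. The coefficients no longer have a fixed sign, and $t$ may have infinitely many critical points in the unit disc. The main work is to prove that no other critical point produces a singularity off the real axis.

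\subsection{Detailed outline of the paper}
Section~\ref{sec:def} collects the facts that we need on triangulations and elliptic functions. In Section~\ref{sec:sol} we solve~\eqref{ED}, and factor $dt/dp$ into Hecke forms. Section~\ref{sec:tri} describes the parametrization on an ideal triangle. In Section~\ref{sec:cont} we glue such triangles to continue $H$ to a doubly slit plane. The asymptotic estimates are proved in Section~\ref{sec:asympt}, and transferred to 3-connected triangulations in Section~\ref{sec:simple}.

\section{Definitions and notation}\label{sec:def}

\subsection{Triangulations}
A \emph{triangulation} is a planar map whose faces all have degree~$3$. It is \emph{rooted} by marking a corner. Multiple edges are allowed, and triangulations with a loop do not contribute to $h_n$. A triangulation is \emph{simple} if it has no loop and no multiple edge. From four vertices on, simple is the same as 3-connected.

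Equation~\eqref{ED} is equivalent to the recurrence
\begin{multline}\label{rec}
q(n+1)(n+2)h_{n+2}=q(q-4)(3n-1)(3n-2)h_{n+1}\\
+2\sum_{i=1}^n i(i+1)(3n-3i+1)h_{i+1}h_{n+2-i},
\end{multline}
with $h_2=q(q-1)$. Thus $H$ is its only solution in $t^2\cs[[t]]$ when $q\neq0$. We write $G=H/q$, $d=4-q$, and
$$
\Delta=t+10G-6tG'+9dt^2,\qquad M=1+dG'+3d^2t.
$$
Then~\eqref{ED} becomes
\beq\label{ED2}
\Delta\,(G''+2d)=6tM.
\eeq

\subsection{Elliptic functions}
Let $\hs$ be the upper half-plane. For $\tau\in\hs$, put $p=e^{2\pi i\tau}$ and $\cL=\pi(\zs+\tau\zs)$. Let $\wp$ be the Weierstrass function of $\cL$, and let $e_1,e_2,e_3$ be its values at $\pi/2$, $\pi\tau/2$, $\pi(1+\tau)/2$. Let $\theta=\theta_1$ be Jacobi's odd theta function, and put $\lambda=\theta'/\theta$ and $\eta=E_2/3$. We have
$$
\lambda'=-\wp-\eta,\qquad \theta''=-8D\theta,\qquad D\eta=\eta^2/4-g_2/48.
$$

Fix $(a,b)\in\rs^2\setminus\frac12\zs^2$, and set $\al=\pi(a+b\tau)$. When no argument is shown, $\wp,\wp',\wp''$ are evaluated at $\al$. Note that $\wp'\ne0$. Consider Kronecker's function
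$$
\Phi(z)=e^{2ibz}\,\frac{\theta'(0)\,\theta(z+\al)}{\theta(z)\,\theta(\al)}=\frac1z+Z+\Phi_1z+\Phi_2z^2+\cdots.
$$
It is multiplied by $e^{2\pi ib}$ and $e^{-2\pi ia}$ when $z$ is translated by $\pi$ and $\pi\tau$. Expanding its logarithm gives
$$
Z=\lambda(\al)+2ib,\qquad 2\Phi_1=Z^2-\wp,\qquad 6\Phi_2=Z^3-3\wp Z-\wp'.
$$
For $|b|<1$ and small $z$, it has the classical expansion (see e.g.~\cite{Zagier})
\beq\label{Kron}
e^{-2ibz}\Phi(z)=\cot z+\cot\al+4\sum_{m,n\ge1}p^{mn}\sin(2mz+2n\al).
\eeq
Our main object is the meromorphic function on $\hs$
$$
S=S_{a,b}(\tau)=\Phi_2/Z^3.
$$
Its poles are the zeros of $Z$, since $\Phi_2=-\wp'/6\ne0$ there. The coefficients $Z,\Phi_1,\Phi_2$ depend only on $\cL$ and on $\al$ modulo $\cL$. They are homogeneous of degrees $-1,-2,-3$. Hence $S_{a,b}$ depends only on $\pm(a,b)$ modulo $\zs^2$, and
\beq\label{modular}
S_{a,b}(\tau+1)=S_{a+b,b}(\tau),\quad S_{a,b}(\tau)=S_{-b,a}(-1/\tau),\quad \overline{S_{a,b}(\tau)}=S_{-a,b}(-\bar\tau).
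\eeq
The same holds for $y:=-3\Phi_1/Z^2$.

\subsection{Hecke forms}
The function $Z=Z_{a,b}(\tau)$ is called a \emph{Hecke form}. Put
$$
Z_0=Z,\qquad Z_1=Z_{a+\frac12,b},\qquad Z_2=Z_{a,b+\frac12},\qquad Z_3=Z_{a+\frac12,b+\frac12}.
$$
By the addition formula, $Z_i=Z+c_i$ for $i=1,2,3$, where $c_i=\wp'/(2(\wp-e_i))$. The elementary symmetric functions of $c_1,c_2,c_3$ are
\beq\label{sym}
\wp''/\wp',\qquad 3\wp,\qquad \wp'/2.
\eeq
In particular,
\beq\label{Phi2}
6\Phi_2=Z(Z_1Z_2+Z_1Z_3+Z_2Z_3)-2Z_1Z_2Z_3.
\eeq
The $Z_i$ are the four branch values of the even elliptic function
$$
\cZ(z)=Z-\frac{\wp'(\al)}{2(\wp(z)-\wp(\al))},
$$
and the addition formula also gives
\beq\label{cZ}
\cZ'^2=4\prod_{i=0}^3(\cZ-Z_i),\qquad 2\cZ(z)\,dz=d\log\frac{\Phi(z)}{\Phi(-z)}.
\eeq

Let $F=\{\tau\in\hs:0\le\Re\tau\le1,\ |\tau-\frac12|\ge\frac12\}$ be the ideal triangle with cusps $0,1,\infty$. We use the following result of~\cite{CKLW}, in the form given in~\cite[Thm.~A]{CL}.

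\begin{Theorem}[Chen, Kuo, Lin, Wang]\label{thm:CKLW}
Let $(a,b)\in[0,1]\times[0,\frac12]$, with $(a,b)\notin\frac12\zs^2$. Then $Z_{a,b}$ has a zero in $F$ if and only if $a,b<\frac12<a+b$. In that case the zero is unique, and lies in the interior of $F$.
\end{Theorem}

\section{Solution of Tutte's equation}\label{sec:sol}

Write $q=4\cos^2\al$. Then $\cos 2n\al$ and $[n]:=\sin(2n\al)/\sin(2\al)$ are polynomials in $q$. Define
$$
A=\sum_{m,n\ge1}[n]\,p^{mn},\qquad B=\sum_{m,n\ge1}m^2[n]\,p^{mn},\qquad C=\sum_{m,n\ge1}m\cos(2n\al)\,p^{mn},
$$
and $L=1+2(4-q)A$.

\begin{Theorem}\label{thm:sol}
Let $p=-t+O(t^2)$ be the power series in $t$ defined by
$$
t=-B/L^3.
$$
Then Tutte's series is given by $H(0)=0$ and
$$
H'(t)=\frac q4\left(\frac{1-24C}{L^2}-1\right).
$$
Moreover, $Dt=L^2\Delta$.
\end{Theorem}

For $q=4$ we recover~\eqref{param4}. The proof rests on the following identities. In them, $D$ acts with $(a,b)$ fixed, and a dot denotes the operator $4Z^{-2}D$.

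\begin{Lemma}\label{lem:der}
We have
\beq\label{factor}
DS=\frac{\wp'\,Z_1Z_2Z_3}{8Z^4},
\eeq
and
\beq\label{system}
\dot y+2\dot S=6S(1+y+3S),\qquad \ddot S+6S\dot y=(4y+18S)\dot S.
\eeq
\end{Lemma}

\begin{proof}
We claim that
\begin{align*}
4DZ&=\eta Z+Z\wp+\tfrac12\wp',& 4D\wp&=2\eta\wp+2\wp^2-\tfrac23\wp''-Z\wp',\\
4D\wp'&=3\eta\wp'-3\wp\wp'-Z\wp'',& 4D\wp''&=4\eta\wp''-2\wp\wp''-12Z\wp\wp'-3\wp'^2.
\end{align*}
When $b=0$, the first identity follows from $\theta''=-8D\theta$. The others follow by repeated differentiation in $\al$, using the value of $D\eta$. When $b\ne0$, the extra term coming from $D\al=-ib/2$ changes $\lambda(\al)$ into $Z$, so the claim still holds.

Put $u=\wp/Z^2$, $v=\wp'/Z^3$ and $w=\wp''/Z^4$. We obtain
$$
\dot u=-\tfrac23w-v-uv,\qquad \dot v=-w-6uv-\tfrac32v^2,\qquad \dot w=-6uw-2vw-12uv-3v^2.
$$
Since $6S=1-3u-v$ and $y=\frac32(u-1)$, it follows that
$$
2\dot S=w+v+3uv+\tfrac12v^2,\qquad \dot y=-w-\tfrac32v(1+u).
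$$
By~\eqref{sym}, the first expression equals $\wp'Z_1Z_2Z_3/Z^6$, which proves~\eqref{factor}. Upon substitution, both sides of the first equation of~\eqref{system} equal $-3Sv$, and both sides of the second equal $-3(1+u+v)\dot S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sol}]
All coefficients are polynomials in $q$, so we may assume $0<\al<\pi/2$. Take $(a,b)=(\al/\pi,0)$. By~\eqref{Kron},
$$
Z=L\cot\al,\qquad \Phi_1=8C-\tfrac13,\qquad \Phi_2=-8B\sin2\al.
$$
Therefore the claimed formulas read
\beq\label{scale}
t=\nu S,\qquad G'=-\frac14+\frac{q}{4d}\,y,\qquad\text{with } \nu=\frac q{4d^2}.
\eeq
Define $\phi$ by $\dot S=10\phi-6Sy+9S^2$. The second equation of~\eqref{system} says that $d\phi/dS=y$. Hence the series $\hat G=-t/4+d\nu^2\phi$ has the derivative shown in~\eqref{scale}. Both $\hat G$ and $\hat G'$ vanish at $p=0$. For this series,
\beq\label{DeltaM}
\Delta=d\nu^2\dot S,\qquad M=\frac q4(1+y+3S)=-\frac{q\,\wp'}{8Z^3},\qquad \hat G''=d\,\dot y/\dot S.
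\eeq
The first equation of~\eqref{system} is now~\eqref{ED2}, so that $\hat G=G$. The first equation of~\eqref{DeltaM} is $Dt=L^2\Delta$.
\end{proof}

\section{The parametrization on an ideal triangle}\label{sec:tri}

In this section we study $S=S_{a,b}$ on $F$, with $0\le a<\frac12$ and $0<b<\frac12$. By~\eqref{factor}, the critical points of $S$ are the zeros of $Z_1Z_2Z_3$. Up to sign, the $Z_i$ are the Hecke forms of indices $(a,b)$, $(a+\frac12,b)$, $(1-a,\frac12-b)$ and $(\frac12-a,\frac12-b)$. Theorem~\ref{thm:CKLW} thus gives the following.

\begin{Lemma}\label{lem:count}
If $a=0$, then $S$ has no pole and no critical point in $F$. If $a>0$ and $a+b<\frac12$, it has no pole and one critical point, which is a zero of $Z_3$. If $a+b>\frac12$, it has one pole and no critical point. These points are interior to $F$.
\end{Lemma}

\subsection{The cusps}\label{sec:cusps}
Put $\be=1-2b$, $X=e^{2i\al}$, $X'=p/X$ and $f(x)=x/(1-x)$. We rewrite~\eqref{Kron} in a form valid for $0<b<1$:
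\beq\label{Four}
\Phi(z)=\frac{e^{-i\be z}}{\sin z}-2i\sum_{m\ge0}f(p^mX)e^{2i(m+b)z}+2i\sum_{m\ge1}f(p^m/X)e^{-2i(m-b)z}.
\eeq
Hence $Z,\Phi_1,\Phi_2$ are convergent power series in $X$ and $X'$. Up to quadratic terms,
\begin{align}
Z&=-i(\be+2X-2X'),\nonumber\\
\Phi_1&=\tfrac16-\tfrac12\be^2+2(1-\be)X+2(1+\be)X',\label{cusp0}\\
\Phi_2&=i\left(\tfrac16(\be^3-\be)+(1-\be)^2X-(1+\be)^2X'\right).\nonumber
\end{align}
With $\sigma(b)=(1-\be^{-2})/6<0$, this gives
\beq\label{cusp}
\begin{aligned}
S&=\sigma(b)+2\be^{-3}\big((1-\be)X-(1+\be)X'\big)+\cdots,\\
y&=\tfrac12(\be^{-2}-3)+2\be^{-3}\big((3\be-1)X+(3\be+1)X'\big)+\cdots.
\end{aligned}
\eeq
Since $b<\frac12$, we have $X'=o(X)$ as $\Im\tau\to\infty$. Thus $\log(S-\sigma(b))$ equals $2\pi i(a+b\tau)$ plus a real constant, up to $o(1)$. It is univalent high enough in any vertical strip. So $S$ approaches $\sigma(b)$ from the \emph{direction} $2\pi(a+b\Re\tau)$.

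The map $\tau\mapsto(\tau-1)/\tau$ preserves $F$ and sends $1\mapsto0\mapsto\infty$. By~\eqref{modular}, it changes $(a,b)$ into $(-a-b,a)$. Hence, when $a>0$ and $a+b\ne\frac12$, the function $S$ extends continuously to the three cusps. Its values there, and the directions that occur in the corresponding corners of $F$, are as follows.
\beq\label{table}
\begin{array}{l|l|l}
\text{cusp}&\text{value}&\text{directions}\\ \hline
\infty&\sigma(b)&[2\pi a,\ 2\pi(a+b)]\\
0&\sigma(a)&[-2\pi(a+b),\ -2\pi b]\\
1,\ \text{ if } a+b<\frac12&\sigma(a+b)&[-2\pi b,\ 2\pi a]\\
1,\ \text{ if } a+b>\frac12&\sigma(1-a-b)&[2\pi b,\ 2\pi(1-a)]
\end{array}
\eeq

\subsection{The sides}

\begin{Lemma}\label{lem:side}
Let $0<a,b<\frac12$. On the imaginary axis $\tau=iT$, the function $S$ is finite and avoids $(-\infty,0]$. Its argument increases strictly from $-\pi$ to $\pi$ as $T$ goes from $0$ to $\infty$.
\end{Lemma}

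By~\eqref{modular}, the lemma applies to the three sides of $F$ whenever $a+b\ne\frac12$, up to a complex conjugation.

\begin{proof}
The first term of~\eqref{Four} contributes purely imaginary numbers to $Z$ and $\Phi_2$. Put $I_m=\Im f(e^{-2\pi|m+b|T}e^{2\pi ia})$, which has the sign of $\sin2\pi a$. Then
$$
\Re Z=2\sum_{m\in\zs}I_m,\qquad \Re\Phi_2=-4\sum_{m\in\zs}(m+b)^2I_m.
$$
Exchanging the two sides of the rectangular lattice gives $Z_{a,b}(iT)=(iT)^{-1}\overline{Z_{b,a}(i/T)}$, and the same relation with $(iT)^{-3}$ for $\Phi_2$. Hence $\Im Z$ and $\Im\Phi_2$ have the sign of $-\sin2\pi b$.

All this holds for $a,b\in(0,1)$, and has two consequences. First, $Z_0,\ldots,Z_3$ lie in four different open quadrants. Second, $1/Z$ and $-\Phi_2$ lie in the first quadrant, so that $\arg(-S)\in(0,2\pi)$. The limits of $\arg S$ are read from~\eqref{table}.

It remains to prove that $D\log S$ is never real. Put $W_i=2Z^2/(\wp'Z_i)$. By~\eqref{Phi2} and~\eqref{factor},
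$$
\frac{3}{2D\log S}=W_1+W_2+W_3-2W_0.
$$
Moreover, for $i=1,2,3$,
$$
W_i-W_0=\frac1{e_i-\wp-\wp'/(2Z)}.
$$
The $e_i$ are real, so the three numbers $\Im(W_i-W_0)$ are all positive, all negative or all zero. By the quadrant property, the $\Im W_i$, for $0\le i\le3$, take both signs. This excludes the third case. In the first case, some $W_i$ with $i\ge1$ has positive imaginary part. Adding to it the two other differences $W_j-W_0$ shows that $\Im(W_1+W_2+W_3-2W_0)>0$. The second case is symmetric.
\end{proof}

\subsection{The critical value}

\begin{Lemma}\label{lem:crit}
Let $0<b<a$ and $a+b<\frac12$. At the critical point $c$ of $S$ in $F$, we have $\Im S(c)<0$.
\end{Lemma}

\begin{proof}
At $\tau=c$ we have $Z_3=0$. Put $s_i=Z_i/Z$ and $Q(s)=(s-s_1)(s-s_2)$. By~\eqref{Phi2}, $6S(c)=s_1s_2$. We first assume that this number is real, and derive a contradiction.

The multipliers of $\Phi$ have modulus $1$, so $|\Phi(z)/\Phi(-z)|=1$ on $\frac12\cL$. By~\eqref{cZ}, the integral of $\cZ\,dz$ between two points of $\frac12\cL$ is purely imaginary. We use the variable $s=\cZ(z)/Z$ and integrate along $[0,1]$. This gives
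$$
\Im\int_0^1\sqrt{\frac s{1-s}}\ \frac{ds}{\sqrt{Q(s)}}=0.
$$
Now $\Im Q(s)=-s\Im(s_1+s_2)$. If $s_1+s_2$ were not real, then $\sqrt Q$ would stay in one open quadrant, which is impossible. Hence $Q$ has real coefficients.

The conjugation $s\mapsto\bar s$ then lifts to an antiholomorphic automorphism of $\cs/\cL$. It fixes $0$, which lies above $s=1$, and preserves $\{\pm\al\}$, which lies above $s=\infty$. It thus induces a reflection of $\hs$, in the extended modular group, that fixes $c$ and changes $S$ into $\bar S$. This reflection preserves the tiling of $\hs$ by the images of $F$. Since $c$ is interior to $F$, it preserves $F$ and exchanges two cusps. But the three values in~\eqref{table} are real and distinct, a contradiction.

By Hurwitz's theorem and Lemma~\ref{lem:count}, the point $c$ depends continuously on $(a,b)$. Hence the sign of $\Im S(c)$ is constant on the connected set of parameters under consideration. To find it, fix $a$ and let $b\to0$, with $p^{1/2}=e^{\pi i\tau}$ of order $b$. Then $Z\to\cot\pi a$ and $Z_1\to-\tan\pi a$, while
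$$
Z_2=2ib+4p^{1/2}\sin2\pi a+o(b),\qquad Z_3=2ib-4p^{1/2}\sin2\pi a+o(b).
$$
By Rouch\'e's theorem, $Z_3$ has a zero with $p^{1/2}\sim ib/(2\sin2\pi a)$. This zero lies in $F$, so it is $c$. There $Z_2\sim4ib$, and $6S(c)\sim-4ib\tan^3\pi a$.
\end{proof}

\subsection{Barriers}

\begin{Lemma}\label{lem:barrier}
\begin{itemize}
\item[$(i)$] If $a,b<\frac12<a+b$, each cusp of $F$ is joined to the pole by an arc of $F$ on which $S$ is real.
\item[$(ii)$] If $0<b<a$ and $a+b<\frac12$, the cusps $0$ and $1$ are joined by a path of $F$ on which $\Im S\le0$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $\cN$ be the set of points of $F$ where $S\in(-\infty,0]$. By Lemmas~\ref{lem:count}--\ref{lem:crit}, it avoids the sides of $F$ and contains no critical point. So it consists of smooth arcs, along which $S$ is monotone. Each arc continues until it reaches a zero, a pole or a cusp. An arc that runs into a cusp does so in the direction $0$ if $S$ is decreasing, and in the direction $\pi$ if $S$ is increasing (modulo $2\pi$). By Section~\ref{sec:cusps}, each such direction inside a corner carries exactly one arc.

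$(i)$ By~\eqref{table}, each corner contains the direction $\pi$, and none contains the direction~$0$. Hence an arc leaves each cusp with $S$ decreasing, and it can only end at the pole.

$(ii)$ Now there is no pole, no corner contains the direction $\pi$, and only the corner at $1$ contains the direction $0$. Hence $\cN$ is a single arc, which joins the cusp $1$ to a zero of $S$. Cut $F$ along $\cN$, and remove a small neighborhood $\{|S|<\delta\}$ of this zero. We obtain a closed topological disc. On it, $h=\arg S\in[-\pi,\pi]$ is continuous, and it is harmonic inside.

By Lemma~\ref{lem:side}, $h$ varies along the boundary as follows. It decreases from $\pi$ to $-\pi$ on the side from $\infty$ to $1$. It equals $-\pi$ on one bank of $\cN$, increases around the zero, and equals $\pi$ on the other bank. It decreases to $-\pi$ on the side from $1$ to $0$, and increases to $\pi$ on the side from $0$ to $\infty$. Thus the part of the boundary where $h<h(c)$ consists of two intervals. One contains the cusp $0$, and the other contains a copy of the cusp $1$.

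Since $c$ is a critical point, the set $\{h<h(c)\}$ has at least two sectors at $c$. They lie in different components of this set. Otherwise a loop through $c$ in $\{h\le h(c)\}$ would enclose points where $h>h(c)$, against the maximum principle. By the minimum principle, each of these components meets the boundary, and so contains one of the two intervals. The cusps $0$ and $1$ are therefore joined, through $c$, within $\{h\le h(c)\}$. Finally, $h(c)<0$ by Lemma~\ref{lem:crit}.
\end{proof}

\section{Analytic continuation and the Beraha numbers}\label{sec:cont}

In this section $0<q<4$. We write $q=4\cos^2(\pi/\ga)$ with $\ga>2$, and put $r=1/\ga$. The Beraha numbers correspond to integer values of $\ga$. Define
\beq\label{rhominus}
\rho_-=\frac{q\,(\ga-1)}{6(4-q)^2(\ga-2)^2},\qquad
\kappa_-=\frac{q^3\,\ga^4}{(4-q)^3(\ga-2)^5}\left(\frac{(\ga-1)(\ga-2)}{6\ga^2}\right)^{\ga}.
\eeq
For $q>2$, we shall see that $t=-B/L^3$ has a unique critical point on $-1<p<0$. We denote its value there by $\rho_+$. For $q\le2$, we set $\rho_+=\infty$.

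\begin{Theorem}\label{thm:cont}
Let $0<q<4$. The series $H$ extends holomorphically to
$$
\Omega=\cs\setminus\big((-\infty,-\rho_-]\cup[\rho_+,\infty)\big).
$$
If $q$ is a Beraha number, it extends holomorphically to $\cs\setminus[\rho_+,\infty)$. Otherwise $-\rho_-$ is a singularity. More precisely, there is a polynomial $P$ such that, as $t\to-\rho_-$ in $\Omega$,
\beq\label{singminus}
H'(t)-P(t)\sim\frac{\ga\kappa_-}{\rho_-}\left(1+\frac t{\rho_-}\right)^{\ga-1}.
\eeq
\end{Theorem}

\begin{proof}
For $q=2$ we have $H=2t^2$, so we exclude this case. Put $\xi=-1/\tau$. By~\eqref{modular} and~\eqref{scale}, $t=\nu S$ with $S=S_{0,r}(\xi)$. On the triangle $F_j=F+j$ of the $\xi$-plane, this function is the translate of $S_{jr,r}$. Note that $\nu\sigma(r)=-\rho_-$.

\smallskip\noindent
{\bf A. The real axis.} The interval $0<p<1$ corresponds to the imaginary $\xi$-axis, which is a side of $F_0$. By Lemma~\ref{lem:count}, $t$ decreases from $0$ to $-\rho_-$ along it, with non-zero derivative. So $H$ continues along $(-\rho_-,0]$.

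The interval $-1<p<0$ corresponds to the semicircle $|\xi-1|=1$, which runs from $0$ to $2$ inside $F_0\cup F_1$. The reflection in this semicircle preserves $F_1$ and changes $S$ into $\bar S$. By Lemma~\ref{lem:count}, the triangle $F_1$ contains exactly one critical point and no pole if $q>2$, and exactly one pole and no critical point if $q<2$. This point must lie on the semicircle. Hence $t$ increases from $0$ to $\rho_+$ until this point is reached, and $H$ continues along $[0,\rho_+)$.

\smallskip\noindent
{\bf B. The upper half-plane.} Assume first that $\ga$ is not an even integer. Let $\ell\ge1$ be the integer such that $\ell<\ga/2<\ell+1$. Consider the ideal polygon $\mathcal P=F_0\cup\cdots\cup F_\ell$, together with its cusps. It is compact, and $S$ is continuous from $\mathcal P$ to the Riemann sphere, with real values at the cusps. The critical value in $F_1$, if there is one, is real. Those in $F_2,\ldots,F_{\ell-1}$ lie in the lower half-plane by Lemma~\ref{lem:crit}. There are none in $F_0$ and $F_\ell$.

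We build a closed curve in $\mathcal P$ on which $S$ never belongs to $\hs$. If $\ell\ge2$, follow the semicircle from $0$ to $2$. Then go from $j$ to $j+1$ inside $F_j$, for $2\le j<\ell$, using Lemma~\ref{lem:barrier}$(ii)$. Go from $\ell$ to $\infty$ through the pole of $F_\ell$, using Lemma~\ref{lem:barrier}$(i)$. Return to $0$ along the imaginary axis. If $\ell=1$, follow the semicircle up to the pole of $F_1$, go to $\infty$, and return in the same way.

By~\eqref{cusp} and Part A, $\Im S>0$ just to the right of the imaginary axis. Let $\cU$ be the component of $S^{-1}(\hs)$ that contains these points. Our curve, viewed in the disc model, winds once around them and does not wind around any point outside $\mathcal P$. Since $\cU$ does not meet the curve, $\cU\subset\mathcal P$. It follows that $S:\cU\to\hs$ is proper and has no critical point. It is therefore a covering, and thus a biholomorphism. Its inverse continues the series $p(t)$ to all of $\hs$, with $|p(t)|<1$.

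If $\ga$ is an even integer, approximate it by non-integer values. The corresponding functions $p(t)$ are bounded by $1$ on $\hs$, and converge near $t=0$. By Vitali's theorem, $p(t)$ again extends to $\hs$, with $|p(t)|<1$.

In both cases $tL^3+B=0$ on $\hs$. Since $L$ and $B$ have no common zero in the unit disc, $L$ does not vanish. By Theorem~\ref{thm:sol}, $H$ is holomorphic in $\hs$. By Part A and reflection, it is holomorphic in $\Omega$.

\smallskip\noindent
{\bf C. The point $-\rho_-$.} We use~\eqref{cusp}, with $\be=1-2r$, $X=e^{2\pi ir\xi}$ and $X'=X^{\ga-1}$. By Section~\ref{sec:cusps}, $S$ can be inverted in a slit neighborhood of $\sigma(r)$, and this inverse continues the one of Part A. It satisfies
$$
X\sim\frac{\be^3\,(S-\sigma(r))}{2(1-\be)}=\frac{\be(1+\be)}{12}\left(1+\frac t{\rho_-}\right).
$$
Now regard $X$ and $X'$ as independent variables. Then $(S,X')$ are local coordinates near $X=X'=0$, and~\eqref{cusp} gives
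$$
y=y_0(S)+\left(\frac8{\be^2(1-\be)}+o(1)\right)X',
$$
where $y_0$ is analytic at $\sigma(r)$. Since $H'=-q/4+q^2y/(4d)$, this yields~\eqref{singminus} when $\ga\notin\zs$.

\smallskip\noindent
{\bf D. Beraha numbers.} Let $\ga$ be an integer. Then $S$ and $y$ are power series in $X$, and $dS/dX\ne0$ at $X=0$. So $H$ is analytic at $-\rho_-$. Negative values of $X$ correspond to the line $\Re\xi=\ga/2$, and the reflection in this line changes $S$ into $\bar S$. It suffices to prove that $S$ decreases to $-\infty$, without meeting a critical point, as $\xi$ comes down this line.

If $\ga=2\ell+1$, the line is an axis of $F_\ell$. This triangle has no critical point, and its unique pole lies on the axis, so we are done. If $\ga$ is even, then $S=S_{1/2,r}(iT)=\overline{S_{r,1/2}(i/T)}$ on the line. By Theorem~\ref{thm:CKLW}, there is no pole or critical point on it. The expansions~\eqref{cusp0}, taken with $\be=0$, give $S\sim-e^{2\pi/T}/(32\sin^22\pi r)$ as $T\to0$.
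\end{proof}

\section{Asymptotics}\label{sec:asympt}

\subsection{The positive singularity}\label{sec:pos}
For $q>2$, let $\Lambda$ be the smallest positive solution of
\beq\label{Lambda}
N(\Lambda)=\frac1{2q},\qquad\text{where}\quad N(x)=\sum_{n\ge1}\frac{[n]\,x^n}{1-(-x)^n}.
\eeq
Let $\rho_+$ be the value of $-B/L^3$ at $p=-\Lambda$. The proof below shows that $\Lambda$ exists, and that this definition agrees with that of Section~\ref{sec:cont} when $q<4$. Let $M_+$ be the value of $M$ at $p=-\Lambda$, which is explicit by Theorem~\ref{thm:sol}. Put
\beq\label{kappaplus}
\kappa_+=q\sqrt{M_+\rho_+^3/(2\pi)}.
\eeq

\begin{Proposition}\label{prop:pos}
Let $q>2$. Then $M_+>0$, and $H$ is analytic along $[0,\rho_+)$. Near $\rho_+$ it is an analytic function of $\sqrt{\rho_+-t}$, and
\beq\label{singplus}
H'(t)=H'(\rho_+)-q\sqrt{2M_+(\rho_+-t)}+O(\rho_+-t).
\eeq
If $q\ge4$, then $\rho_+$ is the only singularity of $H$ in the disc $|t|\le\rho_+$.
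\end{Proposition}

\begin{proof}
We first show that, as $p$ goes from $0$ to $-\Lambda$, the factor $L$ does not vanish, and $-\Lambda$ is the first critical point of $t$. We also show that $M_+\ne0$.

Take $b=0$. For $q>4$, the number $\al$ is purely imaginary. The identities of Section~\ref{sec:sol} remain valid by analytic continuation, with $Z=\lambda(\al)$ and $Z_i=Z+c_i$. Let $p<0$, and assume $|p|<e^{-2|\al|}$ if $q>4$. Then $\al\notin\frac12\cL$, so $\wp'\ne0$. Moreover, $e_3=\bar e_2\ne e_2$. Hence $Z_3=\pm\bar Z_2$ and $Z_2\ne Z_3$, so neither of them vanishes. Finally,
$$
Z_1=\lambda(\al+\pi/2)=-\tan\al\,\big(1-2qN(-p)\big).
$$
By~\eqref{factor}, the critical points of $t$ on this segment are the solutions of $2qN(-p)=1$. By~\eqref{DeltaM}, $M\neq0$ wherever $L\ne0$. For $q=4$, letting $\al\to0$ gives
\beq\label{factor4}
64\,Dt=(\eta+e_1)(\eta+e_2)(\eta+e_3),\qquad \eta+e_1=1-8N(-p),\qquad L=M=1,
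\eeq
and the conclusion is the same.

For $q<4$, our claims now follow from Part A of the proof of Theorem~\ref{thm:cont}. Let $q\ge4$. Then $N$ increases from $0$ to $\infty$ on $[0,e^{-2|\al|})$, so $\Lambda$ exists. By~\eqref{rec}, all $h_n$ are positive, and
\beq\label{Deltapos}
\frac\Delta t=1-(11q-38)t-\sum_{n\ge3}(6n-10)\frac{h_n}q\,t^{n-1}.
\eeq
Suppose that $L$ vanishes on $[-\Lambda,0)$. Then $t$ increases to $+\infty$ before the first zero of $L$. By Pringsheim's theorem $H$ is entire, and $\Delta=Dt/L^2$ has no positive zero. This contradicts~\eqref{Deltapos}, and our claims are proved.

At $p=-\Lambda$ we have $\Delta=0$. From~\eqref{ED2} and $Dt=L^2\Delta$, we obtain at this point
$$
DG'=6tML^2,\qquad D^2t=L^2D\Delta=-6tL^2\,DG'=-36t^2ML^4.
$$
So the critical point is simple. It is a maximum of $t$, hence $M_+>0$. Local inversion gives~\eqref{singplus}.

Let again $q\ge4$. By Pringsheim's theorem, the radius of convergence is $\rho_+$. The series $G$ and $G'$ converge absolutely on the circle $|t|=\rho_+$. Since $\Delta(\rho_+)=0$, Equation~\eqref{Deltapos} shows that $\Delta\ne0$ at all other points of this circle. Equation~\eqref{ED2} is regular at such points, and so $G$ is analytic there.
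\end{proof}

\subsection{The phase transition}

\begin{Proposition}\label{prop:qc}
There exists $q_c\in(B_5,3)$ such that $\rho_+>\rho_-$ for $0<q<q_c$, and $\rho_+<\rho_-$ for $q_c<q<4$. At $q=q_c$ the two values are equal.
\end{Proposition}

\begin{proof}
We may assume $2<q<4$, that is, $\al=\pi r$ with $0<r<\frac14$. We work with $(a,b)=(r,0)$ at $p=-\Lambda$, where $Z>0$, $Z_1=0$ and $Z_3=\bar Z_2$. Put $R=|Z_2|/Z$ and $m=-\Re Z_2/Z$. By~\eqref{Phi2} we have $6S=R^2$, so
$$
\frac{\rho_+}{\rho_-}=\frac{R^2}{\varrho},\qquad\text{with}\quad \varrho=(1-2r)^{-2}-1.
$$
The sum $Z_2+Z_3$ is the logarithmic derivative in $\al$ of $\prod_{n\ge1}(1-2p^{2n-1}\cos4\al+p^{4n-2})$. As $p<0$ and $\al<\pi/4$, it follows that $m>0$.

\smallskip\noindent
{\bf A differential inequality.} Since $p$ is a critical point, the derivative of $R^2$ in $\al$ equals $6\,\partial_\al S$, computed at fixed $p$. Put $P=R^2+2m+1$. By~\eqref{sym},
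$$
3u=R^2+4m+3,\qquad v=-2P,\qquad w=2P(2m+3).
$$
Using $\partial_\al Z=-\wp-\eta$, we obtain
$$
\frac{dR^2}{d\al}=Z\left(-3v-w-(6u+3v)\frac{\wp+\eta}{Z^2}\right)=4Z\left((R^2+m)\frac{\wp+\eta}{Z^2}-mP\right).
$$
For fixed $p$, the function $Z_1=\lambda(\al+\pi/2)$ is concave on $[0,\pi/2)$, because $\wp$ increases on $(\pi/2,\pi)$. It vanishes at $0$, so $\partial_\al Z_1\le0$ at its positive zero. On the other hand,
$$
\partial_\al Z_1=-\wp-\eta+c_1(c_2+c_3-c_1)=-\wp-\eta+(2m+1)Z^2.
$$
Hence $\wp+\eta\ge(2m+1)Z^2$, and $dR^2/d\al\ge4ZR^2(1+m)\ge4ZR^2$.

As $z$ goes from $0$ to $\al$, the function $s=\cZ(z)/Z$ increases from $1$ to $\infty$. By~\eqref{cZ}, the substitution $s=1/(1-x^2)$ and Jensen's inequality,
$$
Z\al=\int_1^\infty\frac{ds}{2\sqrt{s(s-1)}\ |s-Z_2/Z|}\ge\int_0^1\frac{dx}{1+R(1-x^2)}\ge\frac1{1+2R/3}.
$$
We conclude that
\beq\label{ineq}
\frac{d\log R^2}{d\log r}\ge\frac4{1+2R/3},\qquad\text{while}\qquad \frac{d\log\varrho}{d\log r}=\frac1{(1-r)(1-2r)}.
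\eeq

\smallskip\noindent
{\bf Two special values.} For $q=3$, it is classical that $H=\frac3{16}\big((1-8t)^{3/2}-1+12t+8t^2\big)$ (see e.g.~\cite{BBM1}). Thus $\rho_+=\frac18<\frac5{32}=\rho_-$ when $r=\frac16$.

Now let $r=\frac15$. The function $g(z)=(\Phi(z)/\Phi(-z))^5$ is elliptic. It equals $-1$ at $0$ and $1$ at the half-periods. Its only zero and pole are $\mp\al$, of order $5$. So $(g+1/g)/2$ is a polynomial $\Pi(s)$ of degree $5$. Let $Q(s)=(s-Z_2/Z)(s-Z_3/Z)$. Since $g-1/g$ is odd, $\Pi^2-1$ is the product of $s(s-1)Q(s)$ and a square. By~\eqref{cZ} and $Z_1=0$, the polynomial $\Pi-1$ has a triple root at $0$. Therefore, for some constants $k_0\ne0$, $k_1$ and $k_2\ne0$,
$$
\Pi-1=k_0\,s^3Q(s),\qquad \Pi+1=k_0\,(s-1)(s^2+k_1s+k_2)^2.
$$
The coefficients of $s$ and $s^2$ give $k_1=\frac43$ and $k_2=\frac83$. The coefficient of $s^3$ then gives $R^2=Q(0)=\frac{40}9$.

\smallskip\noindent
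{\bf Conclusion.} By~\eqref{ineq}, $R$ increases with $r$. For $\frac15\le r<\frac14$, we thus have $R^2\ge\frac{40}9>3>\varrho$. If $R^2=\varrho$ for some $r\le\frac15$, then $R\le\frac43$. The two derivatives in~\eqref{ineq} are then at least $\frac{36}{17}$ and at most $\frac{25}{12}$ respectively, and $\frac{36}{17}>\frac{25}{12}$. So $R^2/\varrho$ crosses $1$ only upwards. It therefore crosses exactly once, between $r=\frac16$ and $r=\frac15$.
\end{proof}

\subsection{The number of colored triangulations}

\begin{Theorem}\label{thm:asympt}
Let $q>0$, with $q\ne1,2$. Define $\rho_\pm$ and $\kappa_\pm$ by~\eqref{rhominus}, \eqref{Lambda} and~\eqref{kappaplus}. If $q\ge q_c$ or $q=B_5$, then
$$
h_n(q)\sim\kappa_+\,\rho_+^{-n}\,n^{-5/2}.
$$
Otherwise, with $q=4\cos^2(\pi/\ga)$ and $\ga>2$,
$$
h_n(q)\sim\frac{\kappa_-}{\Gamma(-\ga)}\,(-\rho_-)^{-n}\,n^{-\ga-1}.
$$
\end{Theorem}

\begin{proof}
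Theorem~\ref{thm:cont} and Propositions~\ref{prop:pos} and~\ref{prop:qc} identify the dominant singularities of $H$, and provide the continuation required by singularity analysis~\cite[Thms.~VI.4--5]{FS}. We apply it to~\eqref{singminus} and~\eqref{singplus}. The only Beraha numbers in $(0,q_c)$ are $1$, $2$ and $B_5$. At $q=q_c$ both singularities contribute, and the positive one prevails because $\ga+1>5/2$.
\end{proof}

\noindent{\bf Remarks.} 1. The factor $1/\Gamma(-\ga)$ changes sign at $\ga=5$. Hence the polynomials $h_n$ have real roots that converge to $B_5=(3+\sqrt5)/2$. At $B_5$ itself, the growth constant drops by a factor $\rho_+/\rho_-=5/2$.

\noindent
2. As a check, differentiating the second estimate formally at $q=1$ gives $(-27)^nn^{-4}/(243\sqrt3\,\pi)$. This agrees with Tutte's formula~\cite{T73}
$$
h'_{n+2}(1)=(-1)^n\frac{2\,(3n)!}{n!\,(n+1)!\,(n+2)!}.
$$

\section{Three-connected triangulations}\label{sec:simple}

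\subsection{The average number of colorings}
Let $\bar\chi_n(q)$ be the average of $\chi_T(q)$ over rooted simple triangulations with $n$ vertices. Put $Y(t)=H(t)/(q(q-1)t^2)$.

\begin{Theorem}\label{thm:simple}
Let $q\ge4$ be an integer. Put $Y_+=Y(\rho_+)$ and
$$
J=\frac{1+9(4-q)\rho_+}{2(q-1)\rho_+Y_+}.
$$
Then
$$
\bar\chi_n(q)\sim16\sqrt{\frac{2\pi}3}\ \frac{\kappa_+}{\rho_+^2\,J^{5/2}}\left(\frac{27}{256\,\rho_+Y_+^3}\right)^{n-2}.
$$
\end{Theorem}

The value $Y_+$ is explicit, by Theorem~\ref{thm:sol} and the equation $\Delta(\rho_+)=0$.

\begin{proof}
Let $\tilde h_n$ be the sum of $\chi_T(q)$ over rooted simple triangulations with $n$ vertices, and put
$$
\tilde Y(x)=1+\sum_{n\ge3}\frac{\tilde h_n}{q(q-1)}\,x^{n-2}.
$$
Collapsing the maximal $2$-cycles of a rooted loopless triangulation leaves a simple one. If the latter has $n$ vertices, then each of its $3n-6$ edges stands for a triangulated digon, possibly reduced to an edge. Such digons are counted by $Y$. Gluing two graphs along an edge multiplies their chromatic polynomials, up to a factor $q(q-1)$. Hence
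$$
Y(t)=\tilde Y(tY(t)^3).
$$
The map $x=tY^3$ has a positive derivative on $[0,\rho_+]$. By Pringsheim's theorem, the radius of $\tilde Y$ is at least $x_+=\rho_+Y_+^3$. The derivative $d\log x/d\log t$ at $\rho_+$ is $1+3\rho_+Y'(\rho_+)/Y_+$, which equals $J$ because $\Delta(\rho_+)=0$.

Let $k\,(1-t/\rho_+)^{3/2}$ be the first singular term of $Y$. Inverting the relation $\log x=\log t+3\log Y$ shows that $\tilde Y$ is analytic in $\sqrt{x_+-x}$ near $x_+$, and that its first singular term is $kJ^{-5/2}(1-x/x_+)^{3/2}$.

Let us prove that $\tilde Y$ is analytic at every point $x_0\ne x_+$ of modulus $x_+$. Put $U=(\tilde Y-1)/((q-2)x)$. Tutte's decomposition along separating triangles~\cite{T62} gives
$$
U=\Psi(x,U),\qquad\text{with}\quad\Psi(x,u)=1+u\,W(xu^2).
$$
Here $W(z)=(q-3)z+\cdots$ counts, by inner vertices, the simple triangulations with at least one inner vertex and no separating triangle. Their weight is $\chi_T(q)/(q(q-1)(q-2))$, so $W$ has non-negative coefficients. Since $U=1+(q-3)x+\cdots$, we have $|U(x_0)|<U(x_+)<\infty$. Thus $\Psi$ is analytic at $(x_0,U(x_0))$. On $(0,x_+)$ we have $(1-\Psi_u)U'=\Psi_x>0$. Therefore
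$$
|\Psi_u(x_0,U(x_0))|<\Psi_u(x_+,U(x_+))\le1,
$$
and the implicit function theorem applies at $x_0$.

Singularity analysis now gives $\tilde h_n\sim\kappa_+\rho_+^{-2}J^{-5/2}\,x_+^{2-n}\,n^{-5/2}$. It remains to divide by the number of rooted simple triangulations, which is asymptotic to $\frac1{16}\sqrt{3/(2\pi)}\,(256/27)^{n-2}\,n^{-5/2}$~\cite{T62}.
\end{proof}

\subsection{Tutte's four-color average}
Let $K$ and $E$ be the complete elliptic integrals at the modulus $k$ for which $K=2E$. Numerically, $k^2\simeq0.826115$ and $K\simeq2.321050$. Define
$$
\rho=\frac{K^4}{6\pi^4}\simeq\frac1{20.1378},\qquad Y_+=\frac{24(2k^2-1)K^2/\pi^2-5}{60\rho}\simeq1.18960.
$$

\begin{Corollary}\label{cor:four}
The number of properly four-colored rooted triangulations with $n$ vertices satisfies
$$
h_n(4)\sim\sqrt{8\rho^3/\pi}\ \rho^{-n}\,n^{-5/2}.
$$
The average number of four-colorings of a rooted $3$-connected triangulation with $n$ vertices satisfies $\bar\chi_n(4)\sim c\,\mu^{n-2}$, where
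$$
c=2304\sqrt2\,\rho^2\,Y_+^{5/2}\simeq12.40\qquad\text{and}\qquad\mu=\frac{27}{256\,\rho\,Y_+^3}\simeq1.2616.
$$
\end{Corollary}

\begin{proof}
Write $p=-e^{-\pi K'/K}$, for a modulus $k$ that is arbitrary for the moment. The classical formulas for rhombic lattices~\cite[\S18.9]{AS} read
\begin{gather*}
(e_1-e_2)(e_1-e_3)=\left(\frac{2K}\pi\right)^4,\qquad e_1=\frac23\left(\frac{2K}\pi\right)^2(1-2k^2),\\
\eta+e_1=\left(\frac{2K}\pi\right)^2\left(\frac{2E}K-1\right).
\end{gather*}
By~\eqref{factor4}, the point $p=-\Lambda$ is characterized by $\eta=-e_1$, that is, by $K=2E$. At this point, since $g_2=4(e_1^2-e_2e_3)$,
$$
\rho_+=\frac{D\eta}8=\frac{\eta^2}{32}-\frac{g_2}{384}=\frac{(e_1-e_2)(e_1-e_3)}{96}=\rho.
$$
From $\Delta=0$ and $G'=(E_2-1)/4$ we obtain $Y(\rho)=(3E_2-5)/(60\rho)$, with $E_2=-3e_1$. This is the stated value of $Y_+$. Finally, $M_+=1$ and $J=1/(6\rho Y_+)$, and we apply Theorems~\ref{thm:asympt} and~\ref{thm:simple}.
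\end{proof}

The value of $1/\rho$ agrees with the numerical estimate of~\cite{BM}. The number $\Lambda\simeq0.107654$ that occurs here is Halphen's constant, known as the ``one-ninth'' constant of rational approximation~\cite{GR}.

\end{document}
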